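\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{quest}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exa}[subsection]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{Lagrangian fibrations of maximal log symplectic pairs}
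\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the base problem for Lagrangian fibrations of log symplectic pairs with maximal boundary. The base is a finite quotient of a projective toric variety, and away from the image of the boundary it is the quotient of an affine space by a finite linear group. This follows from a Hodge-theoretic criterion for a variety to be a finite quotient of a toric variety.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

All varieties in this paper are defined over the complex numbers.\\

A Lagrangian fibration is the algebro-geometric form of a completely integrable system, and its base is the space of values of the Hamiltonians. The \emph{base problem} asks what this space can be. For a projective irreducible symplectic manifold of dimension $2n$, Matsushita showed that the base is a Fano variety of Picard number one \cite{Mat99}, and Hwang showed that it is $\PP^n$ if it is smooth \cite{Hw08}. The smoothness assumption was removed for $n=2$ in \cite{Ou19}, \cite{HX22}, and recently for all $n$ in \cite{Ope26} (see also \cite{Xu26}).

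Many integrable systems of interest, however, live on non-compact symplectic varieties. In the standard constructions, such as the cluster integrable systems of \cite{GK13}, the base is an affine space because the Hamiltonians are the coefficients of a spectral curve. An abstract system does not come with a spectral curve, and it is not clear why anything of this kind should hold. In Seiberg--Witten theory the same issue appears as the question of whether the functions on a Coulomb branch form a polynomial ring \cite{ALM17}. It is known there that one must at least allow invariants of finite groups \cite{AM18}.

The natural compactifications in this context are log symplectic pairs. We treat those whose boundary is maximal, the condition that the toric boundary of a symplectic torus satisfies. Their Hodge theory was studied by Harder \cite{Har20}, who also showed that they arise as components of good type III degenerations of irreducible symplectic manifolds. Our aims are
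\begin{itemize}
\item to solve the base problem for these pairs, in every dimension and without assuming that the total space or the base is smooth, and
\item to isolate the Hodge-theoretic mechanism behind the answer, which does not involve symplectic geometry.
\end{itemize}

\vspace{0.4cm}
{\textbf{\sffamily{The base of a Lagrangian fibration.}}}

\begin{defn}\label{d-log-symp}
A \emph{log symplectic pair} $(Y,D)$ consists of a normal projective variety $Y$ of dimension $2n$ and a reduced divisor $D$ such that
\begin{itemize}
\item $(Y,D)$ is lc and $Y\setminus D$ is klt, and
\item on the log smooth locus of $(Y,D)$ there is a logarithmic $2$-form $\sigma$ which is everywhere non-degenerate on $\cT_Y(-\log D)$.
\end{itemize}
Then $\sigma^n$ trivialises $K_Y+D$. The pair is \emph{maximal} if on some log resolution there is a point lying on $2n$ divisors of log discrepancy zero.

A \emph{Lagrangian fibration} of $(Y,D)$ is a surjective morphism $f\colon Y\to B$ with connected fibres onto a normal projective variety, whose general fibre is a Lagrangian submanifold of $Y_{\rm reg}\setminus D$.
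\end{defn}

\begin{exa}\label{exa-surface}
Let $Y\to\PP^1$ be a relatively minimal rational elliptic surface with a section, and let $D$ be a fibre of type $I_k$, $k\ge1$. Then $(Y,D)$ is a maximal log symplectic pair with a Lagrangian fibration. Products and symmetric powers give examples in every even dimension. See also Section \ref{s-examples}.
\end{exa}

\begin{thm}\label{t-main}
Let $(Y,D)$ be a maximal log symplectic pair of dimension $2n$ and let $f\colon Y\to B$ be a Lagrangian fibration. Then
\begin{enumerate}
\item $B$ is the quotient of a projective toric variety by a finite group which normalises the torus and acts freely in codimension one;
\item $B\setminus f(D)\simeq\A^n/G$ for a finite group $G\subset {\rm GL}_n(\C)$ of monomial matrices;
\item if $B$ is smooth, then it is toric and $B\setminus f(D)\simeq\A^n$.
\end{enumerate}
\end{thm}

Part (3) is the logarithmic counterpart of Hwang's theorem. Part (2) says that the Hamiltonians are freely generated up to a finite group. The theorem shows in particular that $B$ is unirational. The finite groups cannot be removed, and $B$ need not be rational (Example \ref{exa-perm}).

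The existing theory of log Calabi--Yau pairs \cite{KX16}, \cite{FS23} shows that $B$ is rationally connected. To our knowledge, even its unirationality was not known in general. The results on the compact case quoted above do not apply here: for instance, $B$ can have large Picard number.

\vspace{0.4cm}
{\textbf{\sffamily{A criterion for toric quotients.}}}
Over the smooth locus of $f$, the symplectic form identifies the tangent bundle of $B$ with a Hodge bundle (cf.\ \cite{Mat05}). We will see that in the maximal case this identification is the derivative of a higher normal function. We turn this property into a definition.

\begin{defn}\label{d-frame}
Let $\K$ be the function field of a variety of dimension $n$. A \emph{Hodge frame} on $\K$ consists of admissible variations of mixed Hodge structure $\V\subset\HH$ on a smooth variety $M^\circ$ with function field $\K$, and a surjection $\HH\to\Q(0)$, such that
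\begin{itemize}
\item $\HH/\V$ is constant and $F^0\V=0$,
\item $F^0\HH$ has rank one, so it has a unique section $\omega$ mapping to $1$, and
\item the map $\nabla\omega\colon\cT_{M^\circ}\to F^{-1}\V$ is an isomorphism.
\end{itemize}
We allow ourselves to shrink $M^\circ$.
\end{defn}

A Hodge frame lets us view sections of the canonical extension of $F^{-1}\V$ as vector fields. A divisor is \emph{regular} if these vector fields have no poles along it. It is \emph{lc} if they are exactly the logarithmic vector fields. The precise definitions are in \ref{ss-regular}. A \emph{model} is a normal projective variety with function field $\K$ all of whose prime divisors are regular.

\begin{thm}\label{t-criterion}
Let $M$ be a model of a Hodge frame and let $S\subset M$ be the union of its lc divisors. Then
\begin{enumerate}
\item $M$ is the quotient of a projective toric variety by a finite group which normalises the torus and acts freely in codimension one;
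\item for some $c$, the variety $M\setminus S$ is the quotient of $\Gm^{n-c}\times\A^c$ by a finite group of monomial automorphisms;
\item if $\V$ has weights $\le-3$, then $c=n$.
\end{enumerate}
\end{thm}

Here is the idea of the proof. A Hodge frame makes $M$ into a generalised log Calabi--Yau pair, and a weight argument shows that this pair has a zero-dimensional lc centre. If the Hodge bundle is flat, a finite cover has trivial logarithmic tangent sheaf and is toric (cf.\ \cite{Win04}). Otherwise we perturb the pair until a single lc divisor $E$ remains. Kodaira--Saito vanishing then extends the Euler field along $E$ to a global vector field. This gives a $\Gm$-action with quotient $E$, and $E$ inherits a Hodge frame, so we can use induction.

The perturbation relies on the models of Koll\'ar--Xu and Filipazzi--Svaldi \cite{KX16}, \cite{FS23}. A similar division into two cases is used for a different purpose in \cite{FMM22}. Recognising a cone from a vector field that vanishes on a divisor goes back to \cite{Wah83}.

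\section{\bf Preliminaries}

\subsection{Divisors}
We use the terminology of \cite{KM98}. A \emph{divisor of $\K$} is a prime divisor $P$ on a normal variety with function field $\K$, identified with its valuation $\ord_P$. The coefficient of $P$ in a $\Q$-divisor $\Phi$ is written $\mu_P\Phi$. A divisor of the function field of a torus $T$ is \emph{toric} if it is a boundary divisor of a toric compactification of $T$.

\subsection{Generalised pairs}\label{ss-gen}
We write a projective generalised pair as $(M,\Delta+J)$, where $J$ is the nef part. We need the following facts about generalised lc pairs.

(1) Given finitely many exceptional divisors over $M$ with generalised log discrepancy $\le1$, there is a $\Q$-factorial crepant model which extracts them and whose other exceptional divisors have generalised log discrepancy $0$ \cite[Lemma 4.5]{BZ16}.

(2) There is a $\Q$-factorial generalised dlt model \cite[2.13]{B19}. On it $(M,\Delta)$ is dlt, so the components of $\lfloor\Delta\rfloor$ are normal, and each generalised lc centre is a stratum of $\lfloor\Delta\rfloor$.

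(3) If the pair is generalised klt and $-(K_M+\Delta+J_M)$ is nef and big, then $M$ is of Fano type \cite[2.13]{B19}. Hence it is rationally connected \cite{Zh06}, and it is a Mori dream space if it is $\Q$-factorial \cite{BCHM10}.

\begin{thm}[{\cite[Theorem 4.2]{FS23}, extending \cite[Theorem 49]{KX16}}]\label{t-KX}
Let $(M,\Delta+J)$ be a projective $\Q$-factorial generalised dlt pair with $K_M+\Delta+J_M\sim_\Q0$. There exist a crepant birational map $\phi$ to a projective generalised pair $(\overline M,\overline\Delta+J)$ and a morphism $q\colon\overline M\to Z$ such that
\begin{enumerate}
\item $\lfloor\overline\Delta\rfloor$ is the support of an effective $q$-ample divisor,
\item every generalised lc centre on $\overline M$ dominates $Z$, and
\item $\phi^{-1}$ is an isomorphism over $\overline M\setminus\lfloor\overline\Delta\rfloor$.
\end{enumerate}
\end{thm}

\subsection{Hodge theory}\label{ss-hodge}
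Our variations are rational, graded-polarisable and admissible, and their monodromy preserves a lattice. Morphisms of mixed Hodge structures preserve the Deligne splitting $\bigoplus I^{p,q}$. If $F^0\V=0$, then all Hodge types $(p,q)$ of $\V$ have $p,q\le-1$, so $\V$ has weights $\le-2$.

Let $(X,\Sigma)$ be projective and log smooth. Let $\V$ be a variation on $X\setminus\Sigma$ with unipotent local monodromy. Its canonical extension is a filtered vector bundle with a logarithmic connection, and its formation commutes with pullback \cite{Sch73}, \cite{Kas86}. When $F^0\V=0$, we denote the canonical extensions of $F^{-1}\V$ and $F^{-1}\Gr^W_k\V$ by $\cE$ and $\cE_k$. Then $\cE$ is an iterated extension of the $\cE_k$, and the following hold.

(H1) Each $\cE_k$ is nef \cite{Kaw81}, \cite{FFS14}. Hence $\cE$ is nef.

(H2) If $L$ is ample, then $H^1(X,\cE\otimes\cO_X(K_X+L))=0$. This is Kodaira--Saito vanishing \cite[2.33]{Sa90} applied to each $\cE_k$.

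(H3) Suppose that $X$ is a curve. Then $\cE_k$ is the direct sum of an ample bundle and a unitary flat bundle, and the latter comes from a direct summand of the complex variation $\Gr_k^W\V$ \cite{CK19}. Moreover, the filtered logarithmic de Rham complex is strict and computes the mixed Hodge structure on $H^1(X\setminus\Sigma,\V)$ \cite{SZ85}. In particular,
$$
H^0(X,\Omega^1_X(\log\Sigma)\otimes\cE)\to H^1(X\setminus\Sigma,\V_\C)
$$
is injective.

The last fact does not require $F^0\V=0$.

(H4) At each point of $\Sigma$, the fibre of the canonical extension carries a limit mixed Hodge structure, and the residues of the connection are morphisms of type $(-1,-1)$ \cite{Kas86}. Let $N$ be the residue along a component $E$. It has constant rank and is strict at each point, so it has constant rank on each $\Gr_F^p$. Its cokernel is the canonical extension of an admissible variation on the open stratum of $E$, namely the variation of monodromy coinvariants \cite{Sa90}.

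\section{\bf Regular divisors}

In this section, we attach a generalised pair to a Hodge frame and show that regularity in codimension one controls all divisors over a variety. We fix a Hodge frame on $\K$ until the end of Section \ref{s-toric}. Note that it induces a Hodge frame on every finite extension of $\K$.

\subsection{Regular and lc divisors}\label{ss-regular}
A \emph{resolution} of the frame is a projective log smooth pair $(X,\Sigma)$ with $X\setminus\Sigma$ open in $M^\circ$. After enlarging $\Sigma$, Kawamata's construction \cite{Kaw81} gives a finite Galois cover $\tau\colon(X',\Sigma')\to(X,\Sigma)$ of log smooth pairs, \'etale outside $\Sigma$, on which the local monodromy is unipotent. The reduced preimage of each component of $\Sigma$ is smooth, and the ramification indices can be made as divisible as we wish. We call this a \emph{unipotent cover}. On $X'$, the map $\nabla\omega$ gives an inclusion
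$$
\tau^*\cT_X(-\log\Sigma)=\cT_{X'}(-\log\Sigma')\subseteq\cE
$$
which is an equality outside $\Sigma'$. We regard sections of $\cE$ as rational vector fields.

Let $P$ be a divisor of $\K$. Choose $X$ so that $P$ is a component of $\Sigma$, and let $P'\subset X'$ lie over $P$ with ramification index $r$. Define
$$
a(P)=\frac1r\,{\rm length}_{P'}\big(\cE/\cT_{X'}(-\log\Sigma')\big)\ge0 .
$$
The \emph{pole order} of a non-zero rational $1$-form $\alpha$ at $P$ is
$$
p_P(\alpha)=-\frac1r\min_\xi\ord_{P'}\alpha(\xi),
$$
where $\xi$ runs through the stalk of $\cE$ at the generic point of $P'$. These numbers are independent of the choices because $\cE$ commutes with pullback. We say $\alpha$ is \emph{bounded} at $P$ if $\alpha=0$ or $p_P(\alpha)\le0$.

We call $P$ \emph{regular} if $dg$ is bounded at $P$ for every $g\in\cO_P$, that is, if $\cE\subseteq\tau^*\cT_X$ at the generic point of $P'$. We call $P$ \emph{lc} if $a(P)=0$. Lc divisors are regular.

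Suppose that $P$ is regular, and let $t,x_2,\dots,x_n$ be coordinates at a general point of $P=\{t=0\}$. Since $\cE$ lies between $\tau^*\cT_X(-\log P)$ and $\tau^*\cT_X$, we have $a(P)\le1$, and $\cE$ has the local basis
$$
t^{1-a(P)}\partial_t,\ \partial_{x_2},\ \dots,\ \partial_{x_n}. \eqno(*)
$$
Consequently, for $g\in\K^*$, the form $\dlog g$ is bounded at $P$ if $\ord_Pg=0$, and it has pole order exactly $a(P)$ otherwise.

\begin{lem}\label{l-hartogs}
Let $U$ be a normal quasi-projective variety with function field $\K$, let $\Phi$ be a $\Q$-Cartier $\Q$-divisor on $U$, and let $\alpha\ne0$ be a rational $1$-form. If $p_P(\alpha)\le\ord_P\Phi$ for every prime divisor $P$ on $U$, then the same holds for every divisor $P$ over $U$.
\end{lem}
\begin{proof}
Take a unipotent cover $X'$ mapping to a compactification of $U$. After blowing up $X'$ and pulling back $\cE$, the image of $\cE$ under $\alpha$ is an invertible sheaf $\cO(A)$. The coefficients of $A$ are the pole orders of $\alpha$ multiplied by the ramification indices. By (H1), $A$ is nef.

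Let $U'$ be the normalisation of $U$ in the function field of $X'$. The difference between $A$ and the pullback of $\Phi$ is nef over $U'$, and its pushdown to $U'$ is $\le0$. So it is $\le0$ by the negativity lemma.
\end{proof}

\begin{lem}\label{l-moving}
Let $U$ be as in Lemma \ref{l-hartogs} and let $P\subset U$ be a $\Q$-Cartier prime divisor. Assume that a multiple of $P$ has local equations $g_i$ on an open cover $\{U_i\}$ such that
\begin{itemize}
\item $\dlog g_i$ is bounded at every prime divisor of $U_i$ other than $P$,
\item $\dlog g_i$ is not bounded at $P$ when $U_i$ meets $P$, and
\item $\dlog(g_i/g_j)$ is bounded at $P$ when $U_i$ and $U_j$ meet $P$.
\end{itemize}
Then $P\cdot C\ge0$ for every complete curve $C\subset P$ through a general point of $P$.
\end{lem}
\begin{proof}
The number $s=p_P(\dlog g_i)>0$ does not depend on the chart meeting $P$. Let $\Phi'$ be the pullback of $sP$ to the part of a unipotent cover lying over $U$. We can assume that $\Phi'$ is integral. By Lemma \ref{l-hartogs}, the $\dlog g_i$ are local sections of $\cE^\vee(\Phi')$ and their differences are local sections of $\cE^\vee$. So they agree after restriction to a component $P'$ lying over $P$. They define a non-zero map $\cE|_{P'}\to\cO_{P'}(\Phi')$. Now restrict this map to a curve in $P'$ covering $C$ and apply (H1).
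\end{proof}

\subsection{The generalised pair of a model}\label{ss-pair}
On a resolution $X$ put
$$
\Delta_X=\sum_{P\subset X}(1-a(P))P,\qquad J_X=-(K_X+\Delta_X).
$$
By the definition of $a(P)$ we have $\tau^*J_X\sim_\Q\det\cE$. So $J_X$ is nef. Moreover, $J_X$ pulls back to the corresponding divisor on every higher resolution. Thus a model $M$ carries a generalised lc pair $(M,\Delta+J)$ with $K_M+\Delta+J_M=0$, whose generalised log discrepancies are the numbers $a(P)$. Regularity is what ensures $\Delta\ge0$.

By \ref{ss-gen}, we can extract any finite set of regular divisors over $M$, and we can take a $\Q$-factorial generalised dlt model. The results are again models.

\begin{lem}\label{l-same-divisors}
A regular divisor which is not lc appears on every model.
\end{lem}
\begin{proof}
Assume it is exceptional over a model $M$, and extract it by a $\Q$-factorial model $M_1\to M$. Let $\Phi\ne0$ be the sum of the exceptional divisors that are not lc. By \cite[Lemma 3.6.2]{BCHM10}, some component $P$ of $\Phi$ is covered by curves $C$ with $\Phi\cdot C<0$. For a general such curve, $P\cdot C<0$. On the other hand, all the prime divisors on $M_1$ are regular and $a(P)>0$. So any local equations of a multiple of $P$ satisfy the assumptions of Lemma \ref{l-moving}, a contradiction.
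\end{proof}

\section{\bf Lc divisors}

In this section, we restrict Hodge frames to lc divisors and deduce that the generalised pair of a model has a zero-dimensional lc centre.

\subsection{Adjunction}\label{ss-adj}
Let $E$ be an lc divisor on a resolution $X$, let $E'$ be a component of its preimage on a unipotent cover, and let $N$ be the residue of $\HH$ along $E'$. The kernel of
$$
\cT_{X'}(-\log\Sigma')|_{E'}\to\cT_{E'}(-\log(\Sigma'-E'))
$$
is generated by the Euler section $s\partial_s$, where $s$ is a local equation of $E'$. Its image in $\cE|_{E'}$ is $\eta:=N\omega$. This is non-zero as $E$ is lc, hence nowhere zero by (H4).

Since $\HH/\V$ is constant, $N\HH\subset\V$. By (H4) we get variations $\V/N\HH\subset\HH/N\HH$ on the open stratum of $E'$. By strictness, the canonical extension of $F^{-1}(\V/N\HH)$ is
$$
\cE_E:=\cE|_{E'}/\cO_{E'}\eta .
$$
The inertia group of $E'$ acts trivially on $\omega$, on $\HH/\V$, and on $\cE|_{E'}$, because $\cE=\tau^*\cT_X(-\log\Sigma)$ at the generic point of $E'$. Taking invariants, we descend the two variations to an open subset of $E$. They form a Hodge frame on $\C(E)$, whose bundle on $E'$ is $\cE_E$. Its inclusion $\cT_{E'}(-\log(\Sigma'-E'))\subseteq\cE_E$ is induced by that on $X'$.

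\begin{lem}\label{l-adj}
Let $U$ be a normal quasi-projective variety with function field $\K$ whose prime divisors are regular. Let $E\subset U$ be a normal lc divisor and $Q\subset E$ a prime divisor. Then
\begin{enumerate}
\item $Q$ is regular for the Hodge frame on $\C(E)$;
\item if $\alpha,\Phi$ satisfy the assumption of Lemma \ref{l-hartogs}, $E\not\subset\Supp\Phi$, and $\alpha$ is regular at the generic point of $E$ with $\alpha|_E\neq0$, then $p_Q(\alpha|_E)\le\mu_Q(\Phi|_E)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (2), Lemma \ref{l-hartogs} says that over $U$ the form $\alpha$ is a section of $\cE^\vee$ twisted by the pullback of $\Phi$. Its restriction to $E'$ kills $\eta$, so it is a section of the corresponding twist of $\cE_E^\vee$. This proves (2). For (1), lift $g\in\cO_{E,Q}$ to a function $\tilde g$ regular near the generic point of $Q$ in $U$. Then apply (2) to $d\tilde g$ and $\Phi=0$. Normality of $E$ ensures that $\cO_{E,Q}$ is the whole valuation ring of $Q$.
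\end{proof}

\begin{lem}\label{l-residue}
Let $C$ be a smooth projective curve and $C\to X'$ a non-constant morphism to a unipotent cover whose image is not inside $\Sigma'$. Then the pullback of $\nabla\omega$ to $C$ has a non-zero residue.
\end{lem}
\begin{proof}
Let $C^\circ$ be the preimage of $X'\setminus\Sigma'$. The image of $\omega$ in $\HH/\V$ is a constant vector in $I^{0,0}$. The connecting map $\HH/\V\to H^1(C^\circ,\V)$ is a morphism of mixed Hodge structures, and it sends this vector to the class of $\nabla\omega$. So this class lies in $I^{0,0}$. It is non-zero by (H3).

Suppose that all the residues vanish. Then $\nabla\omega$ is a section of $\Omega_C^1\otimes\mathcal V$, where $\mathcal V$ is the canonical extension of $\V$. The complex $\mathcal V(-(C\setminus C^\circ))\to\Omega^1_C\otimes\mathcal V$ computes cohomology with compact support, so the class comes from $H^1_c(C^\circ,\V)$. This group has weights $\le-1$ as $\V$ has weights $\le-2$, a contradiction.
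\end{proof}

From now on we assume that the Hodge frame has a model.

\begin{prop}\label{p-point}
On every resolution there is a point lying on $n$ lc divisors.
\end{prop}
\begin{proof}
The sub-pairs $(X,\Delta_X)$ are crepant birational to each other, so the claim is independent of the resolution \cite[Proposition 11]{dFKX17}. We apply induction on $n$, the case $n=0$ being trivial. Let $M$ be a generalised dlt model and $X\to M$ a resolution.

A general complete intersection curve on $M$ lifts to $X$, and it meets $\Sigma$ only transversally at general points of divisors $P$ of $M$. By Lemma \ref{l-residue}, for one such $P$ the field $t\partial_t$ does not vanish along $P$ as a section of $\cE$. By $(*)$ this means $a(P)=0$. So $M$ contains an lc divisor $E$.

Since $E$ is normal, it is a model of the induced frame by Lemma \ref{l-adj}. By induction, there is a point of its birational transform on $X$ which lies on $n-1$ further components of $\Sigma$, and over which $\cT_{E'}(-\log(\Sigma'-E'))=\cE_E$. Since $\eta$ is nowhere zero, $\cT_{X'}(-\log\Sigma')=\cE$ over the same point. Hence all $n$ components through this point are lc.
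\end{proof}

\begin{lem}\label{l-ample}
Let $x\in X'$ lie over a point as in Proposition \ref{p-point}. Let $C\to X'$ be a curve as in Lemma \ref{l-residue} passing through $x$. Then for each $k\le-3$, the bundle $\cE_k|_C$ is ample or zero.
\end{lem}
\begin{proof}
Near $x$ we have $\cT_{X'}(-\log\Sigma')=\cE$. So the fibre of $\cE$ at $x$ is spanned by $N_1\omega,\dots,N_n\omega$, where the $N_i$ are the residues. These vectors lie in $I^{-1,-1}$ by (H4). Thus, in the limit mixed Hodge structure of $\V$ at $x$, the piece $\Gr_F^{-1}$ occurs only in weight $-2$. The same holds for the subquotient $\Gr^W_k\V$. It also holds for the limit along $C$ at a point over $x$, which has the same Hodge numbers.

A unitary flat summand of $\cE_k|_C$ has type $(-1,k+1)$. Its local monodromy is unitary and unipotent, hence trivial, so it contributes to the limit in weight $k$. Therefore it is zero, and we conclude by (H3).
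\end{proof}

\begin{prop}\label{p-affine}
There exist a model $\overline M$ and an effective ample $\Q$-divisor $H$ on it such that $\Supp H$ is the union of the lc divisors on $\overline M$ and contains the centre of every lc divisor of $\K$. Moreover,
\begin{enumerate}
\item every model with a birational morphism to $\overline M$ is of Fano type;
\item let $\mathcal A\subset\K$ be the ring of functions with no pole along any regular non-lc divisor; then $\mathcal A$ has fraction field $\K$, and every lc divisor is a pole of some element of $\mathcal A$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Theorem \ref{t-KX} to a generalised dlt model $M$. By Proposition \ref{p-point}, some generalised lc centre is a point, so $Z$ is a point. Since $M$ is generalised dlt, \ref{t-KX}(3) shows that no generalised lc centre meets $\overline M\setminus\lfloor\overline\Delta\rfloor$. It also shows that each prime divisor on $\overline M$ is lc or appears on $M$. This gives the first claim.

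Let $M_1\to\overline M$ be a birational morphism from a model. By Lemma \ref{l-same-divisors}, the pullback $H_1$ of $H$ is supported on lc divisors. For small $\epsilon>0$, subtracting $\epsilon H_1$ from the boundary on $M_1$ gives a generalised klt pair whose anti-log canonical divisor is $\epsilon H_1$. This proves (1). By the same lemma, $\mathcal A$ is the coordinate ring of the affine variety $\overline M\setminus\Supp H$, and (2) follows.
\end{proof}

\section{\bf Lifting the Euler field}

In this section, we construct the $\Gm$-action used in the induction. The quotient by this action has orbifold divisors, so we allow multiplicities from the start.

\subsection{Multiplicities}
A \emph{multiplicity function} $m$ assigns a positive integer $m_P$ to each regular non-lc divisor $P$, so that $m_Pa(P)\le1$ for all $P$ and $m_P=1$ for all but finitely many $P$. On a model $M$, let $S$ be the sum of the lc divisors and put
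$$
\Delta_m=S+\sum\Big(1-\frac1{m_P}\Big)P\le\Delta .
$$
Then $-(K_M+\Delta_m)=(\Delta-\Delta_m)+J_M$.

\begin{prop}\label{p-action}
Let $M$ be a $\Q$-factorial generalised dlt model with a birational morphism to $\overline M$. Assume that $K_M+\Delta_m\not\equiv0$. Then, perhaps after extracting one lc divisor, $M$ has a faithful $\Gm$-action which
\begin{itemize}
\item fixes an lc divisor $E\subset M$ pointwise, and
\item preserves every lc divisor on $M$ and every divisor $P$ with $m_P\ge2$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1.} In this step we find a complement of $(M,\Delta_m)$ which is not lc. By Proposition \ref{p-affine}, $M$ is a Mori dream space. Let $P\subset M$ be a non-lc prime divisor. Every variety in an MMP on $P$ is a model, so the MMP does not contract $P$ by Lemma \ref{l-same-divisors}. Thus it consists of flips and makes $P$ semi-ample, so $P$ is movable. Also, $J_M$ is a limit of movable divisors, and the movable cone is closed.

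Hence $-(K_M+\Delta_m)$ is movable and not numerically trivial, so some multiple of it has two independent sections. By Proposition \ref{p-point}, $S$ has a zero-dimensional stratum $x$. Pick $0\le\Lambda\sim_\Q-(K_M+\Delta_m)$ passing through $x$. The exceptional divisor of the blowup of $x$ is lc for the frame, but it has negative log discrepancy with respect to $(M,\Delta_m+\Lambda)$.\\

\emph{Step 2.} In this step we single out $E$. Take a high resolution $\pi\colon X\to M$ and write
$$
K_X+\Theta=\pi^*(K_M+\Delta_m+\Lambda).
$$
Then $\Theta-\Delta_X\sim_\Q J_X$, and by Step 1 this divisor has a positive coefficient along some lc divisor. We can assume $\Supp\Theta\subset\Sigma$.

By Kodaira's lemma we can also assume that there is an ample $\Q$-divisor $A$ supported in $\Sigma$, obtained by subtracting a small effective divisor from the pullback of $H$. Its coefficients are positive along all the lc divisors on $X$, and non-positive along the non-lc divisors of $M$. Let $\lambda>0$ be the largest number such that
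$$
\mu_P\big(\lambda(\Theta-\Delta_X)-A\big)\le0\quad\text{for all lc divisors }P\subset X .
$$
After perturbing $A$, equality holds for exactly one lc divisor $E$. For a small rational $\epsilon>0$ put
$$
\Gamma=\Delta_X+\epsilon\big(\lambda(\Theta-\Delta_X)-A\big).
$$
Then
\begin{itemize}
\item $L:=-(K_X+\Gamma)\sim_\Q(1-\epsilon\lambda)J_X+\epsilon A$ is ample,
\item $\mu_E\Gamma=1$ and all the other coefficients of $\Gamma$ are $<1$,
\item $\mu_P\Gamma\ge0$ for every lc divisor $P\subset X$, and
\item $\mu_P\Gamma\ge1-1/m_P$ for every non-lc divisor $P$ of $M$.
\end{itemize}
The last inequality holds because both $\Delta_X$ and $\Theta$ satisfy it.

Suppose that $E$ is exceptional over $M$. It has log discrepancy $<1$ for the generalised klt pair in the proof of Proposition \ref{p-affine}. So by \ref{ss-gen}(1) we can replace $M$ with a model extracting only $E$.\\

\emph{Step 3.} In this step we construct a vector field. Choose a unipotent cover $\tau\colon X'\to X$ such that $\tau^*\Gamma$ is integral. For each component $P$ of $\Sigma$, let $P'$ now denote its whole reduced preimage and let $r_P$ be the ramification index. Put
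$$
R=\sum_{P\ne E}(r_P-1-r_P\,\mu_P\Gamma)P' .
$$
This is effective since $r_P\,\mu_P\Gamma$ is an integer less than $r_P$. By the ramification formula,
$$
R-E'=K_{X'}+\tau^*L .
$$
So $H^1(X',\cE(R-E'))=0$ by (H2). Therefore the Euler section $\eta$, viewed as a section of $\cE(R)|_{E'}$, lifts to a section $\xi$ of $\cE(R)$. As $\eta$ is Galois invariant, we can average and assume that $\xi$ is invariant. It is then a rational vector field on $M$.\\

\emph{Step 4.} We examine $\xi$ along a prime divisor $P$ of $M$, in the coordinates of $(*)$. Assume first that $P\ne E$, and put $\beta=\mu_P\Gamma\ge0$. The coefficient of $R$ along $P'$ is less than $r_P(1-\beta)$. Thus
$$
\ord_P\xi(x_i)>\beta-1\ge-1,\qquad\ord_P\xi(t)>\beta-a(P)\ge-1 .
$$
Since these orders are integers, $\xi$ is regular along $P$. Moreover, $\xi$ is tangent to $P$ whenever $\beta\ge a(P)$. This holds if $P$ is lc. It also holds if $m_P\ge2$, because then
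$$
\beta\ge1-1/m_P\ge1/m_P\ge a(P).
$$
Along $E$, after rescaling $\xi$, we have $\xi(x_i)\in(t)$ and $\xi(t)\equiv t$ modulo $t^2$. As $M$ is normal, $\xi$ is a global vector field on $M$.\\

\emph{Step 5.} Let $\mathcal G\subset\Aut^0(M)$ be the subgroup which fixes $E$ pointwise and preserves the divisors listed in the proposition. It is a linear algebraic group because $M$ is rationally connected. By Step 4, its Lie algebra contains $\xi$.

The group $\mathcal G$ acts linearly on the conormal sheaf of $E$ modulo torsion. This is a sheaf of rank one on the projective variety $E$, so the action is by a character. The derivative of this character on $\xi$ is non-zero. Hence the character is non-trivial on some subgroup $\Gm\subset\mathcal G$, and this subgroup gives the required action.
\end{proof}

\section{\bf Toric quotients}\label{s-toric}

In this section, we prove Theorem \ref{t-criterion}. We begin with the statement that we will prove by induction.

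\begin{defn}
Let $M$ be a model and $m$ a multiplicity function. A \emph{toric presentation} of $(M,m)$ consists of a torus $T$, a finite group $G$ of automorphisms of the variety $T$, and an identification $\K=\C(T)^G$ with the following property. Every divisor of $\C(T)$ lying over a prime divisor $P$ of $M$ is either
\begin{itemize}
\item toric, or
\item a prime divisor on $T$, in which case $P$ is not lc and the ramification index is $m_P$.
\end{itemize}
\end{defn}

Recall that every automorphism of the variety $T$ is monomial, that is, a group automorphism followed by a translation.

\begin{lem}\label{l-toric}
Given a toric presentation, the normalisation $Z$ of $M$ in $\C(T)$ is a toric variety with open orbit $T$.
\end{lem}
\begin{proof}
The invariant vector fields of $T$ are regular along toric divisors and along prime divisors on $T$. So they are global vector fields on $Z$. Consider the subgroup of $\Aut^0(Z)$ which preserves each character of $T$ up to a scalar. It is a closed subgroup, it embeds into $T$, and its Lie algebra contains all the invariant vector fields. Thus it equals $T$.
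\end{proof}

\begin{lem}\label{l-flat}
Let $M$ be a $\Q$-factorial model with $K_M+\Delta_m\equiv0$. Then $(M,m)$ has a toric presentation.
\end{lem}
\begin{proof}
Both $\Delta-\Delta_m$ and $J_M$ are pseudo-effective, so $\Delta=\Delta_m$ and $J_M\equiv0$. Thus $a(P)=1/m_P$ for each non-lc divisor $P$ of $M$. By the negativity lemma $J_X\equiv0$ on a resolution $X\to M$, so $\det\cE\equiv0$. Then $\cE_k=0$ for $k\le-3$ by Lemma \ref{l-ample} and (H1). Hence $\cE=\cE_{-2}$.

The variation $\Gr_{-2}^W\V$ is polarisable of type $(-1,-1)$ and has an invariant lattice, so its monodromy group $G$ is finite. Let $Z\to M$ be the corresponding normal Galois cover. The local monodromy around a prime divisor $P\subset M$ can be read off from the action of inertia on the basis $(*)$. Its eigenvalues are $e^{\pm2\pi ia(P)},1,\dots,1$. So $Z\to M$ is unramified along the lc divisors and has ramification index $m_P$ along the others. Applying $(*)$ again, we see that $Z$ is a model of the induced frame, and that in codimension one $\cE$ is the pullback of $\cT_Z(-\log S_Z)$. Here $S_Z$ is the union of the lc divisors on $Z$.

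Write the image of $\nabla\omega$ in $\Gr^W_{-2}\V$ in terms of a flat basis over $Z$. We get $1$-forms $\theta_1,\dots,\theta_n$ which are closed, logarithmic on every resolution, and form a basis of $\cE^\vee$. The dual vector fields commute, and they form a basis of $\cT_Z(-\log S_Z)$ in codimension one. They span the Lie algebra of the identity component $T$ of the group
$$
\{g\in\Aut^0(Z): g^*\theta_i=\theta_i\text{ for all }i\}.
$$
So $T$ is commutative of dimension $n$ and has an open orbit. This orbit is isomorphic to $T$, and the $\theta_i$ form a basis of its invariant forms.

By Proposition \ref{p-affine}, $Z$ is rationally connected, so $T$ is linear. It has no additive factor because the invariant form $dx$ on $\A^1$ is not logarithmic at infinity. So $T$ is a torus. The group $G$ preserves the span of the $\theta_i$, hence it preserves the open orbit. Finally, the prime divisors of $Z$ outside this orbit are exactly the components of $S_Z$.
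\end{proof}

\begin{prop}\label{p-presentation}
For every model $M$ and multiplicity function $m$, there is a toric presentation of $(M,m)$.
\end{prop}
\begin{proof}
\emph{Step 1.} We apply induction on $n$, the case $n=0$ being trivial. We can replace $M$ with any model on which all the prime divisors of $M$ appear. So, extracting divisors over $\overline M$, we can assume that $M$ is $\Q$-factorial generalised dlt with a morphism to $\overline M$. By Lemma \ref{l-flat} we can assume $K_M+\Delta_m\not\equiv0$. Replacing $M$ again, we get $E$ and a $\Gm$-action as in Proposition \ref{p-action}.

By \cite{BB73}, $M$ has an invariant open subset $E^\circ\times\A^1$, where $E^\circ\subset E$ is open and the coordinate $t$ on $\A^1$ has weight one. In particular, $\K=\C(E)(t)$. We equip $\C(E)$ with the Hodge frame of \ref{ss-adj}. This frame has a model, by Lemma \ref{l-adj} applied on a generalised dlt model of $M$.

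Let $P\subset M$ be an invariant prime divisor. Then
$$
\ord_P\Big(\sum g_it^i\Big)=\min_i\ord_P(g_it^i)\quad\text{for }g_i\in\C(E).
$$
If $\ord_P$ is trivial on $\C(E)$, then $P$ is given by $t=0$ or $t=\infty$. Otherwise it restricts to $e\cdot\ord_Q$ for a divisor $Q$ of $\C(E)$ and a positive integer $e$, which is coprime to $l:=\ord_Pt$. In this case we say that $P$ \emph{lies over $Q$ with slope $l/e$}. Apart from finitely many exceptions, $Q$ is a divisor on $E^\circ$, $e=1$, and $l=0$.\\

\emph{Step 2.} Assume $P$ lies over $Q$ with slope $l/e$. We claim that
\begin{enumerate}
\item $Q$ is regular and $a(Q)\le a(P)/e$;
\item if $Q$ is not lc, then no other invariant prime divisor of $M$ lies over $Q$.
\end{enumerate}
Choose a smooth affine variety $W$ with function field $\C(E)$ and a smooth morphism $s\colon W\to\A^1$ such that $s^{-1}(0)=Q$ and $W\setminus Q\subset E^\circ$. Let $U_0$ be the affine toric surface with torus coordinates $s,t$ whose cone is spanned by $(e,l)$ and $(0,1)$. Put $U=W\times_{\A^1}U_0$.

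The variety $U$ is normal with function field $\K$. Its prime divisors are $P$ and those on $(W\setminus Q)\times\A^1$, so they are all regular. The divisor $E$ on $U$ is isomorphic to $W$. Hence $Q$ is regular by Lemma \ref{l-adj}(1). Applying Lemma \ref{l-adj}(2) to $\alpha=\dlog s$ and $\Phi=\frac{a(P)}e\,{\rm div}(s)$ gives
$$
a(Q)=p_Q(\dlog s)\le a(P)/e .
$$

Now assume that a second divisor $P_1$ lies over $Q$. By symmetry we can assume that it has the larger slope, so it has a centre on $U$. The function $u=t^es^{-l}$ has divisor $eE$ on $U$. As $E$ is lc, $\dlog u$ is bounded at every prime divisor of $U$. By Lemma \ref{l-hartogs} it is bounded at $P_1$. But $P_1$ is regular and $\ord_{P_1}u\ne0$, so $a(P_1)=0$. Then $a(Q)=0$ by (1) applied to $P_1$. This proves (2).\\

\emph{Step 3.} Let $Q$ be a regular non-lc divisor of $\C(E)$. If an invariant prime divisor $P$ lies over $Q$, then by Step 2 it is unique and not lc, and we put $m_Q=e\,m_P$. If there is no such $P$, we put $m_Q=1$. In the first case
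$$
m_Qa(Q)\le m_Pa(P)\le1,
$$
so this is a multiplicity function.

Take a model of $\C(E)$ on which all the divisors $Q$ of Step 1 appear. This is possible because they are regular and all but finitely many of them appear on any given model. By induction there is a toric presentation $\C(E)=\C(T_E)^G$ of this model with the multiplicities just defined.

By Lemma \ref{l-toric}, each prime divisor $Q'$ on $T_E$ lies over a regular non-lc divisor $Q$ with ramification index $m_Q$. As $T_E$ is factorial, there is $h\in\C(T_E)^*$ such that for every such $Q'$,
$$
\ord_{Q'}h=\begin{cases}l\,m_P&\text{if some $P$ lies over $Q$ with slope }l/e,\\0&\text{if no $P$ lies over $Q$.}\end{cases}
$$
Put $z=t/h$ and $T=T_E\times\Gm$, with $z$ as the last coordinate. Let $G$ act on $\C(T)=\C(T_E)(t)$ fixing $t$, so that $\C(T)^G=\K$. The divisor of $h$ on $T_E$ is $G$-invariant, so $G$ multiplies $z$ by units of $T_E$. Hence $G$ acts on $T$.\\

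\emph{Step 4.} We check that this is a toric presentation of $(M,m)$. Let $w$ be a divisorial valuation of $\C(T)$ lying over a prime divisor $P\subset M$.

Assume first that $P$ is not invariant. Then $P$ is not lc and $m_P=1$. Shrink $E^\circ$ so that the cover is \'etale over it, with preimage inside $T_E$, and so that $h$ is a unit on this preimage. The complement of $E^\circ\times\Gm$ in $M$ is invariant, so $P$ meets $E^\circ\times\Gm$. Thus $w$ is given by an unramified prime divisor on $T$.

Now assume that $P$ is invariant. The connected group $\Gm$ permutes the finitely many extensions of $\ord_P$, so it fixes $w$. Therefore
$$
w\Big(\sum g_iz^i\Big)=\min_i\big(w(g_i)+i\,w(z)\big)\quad\text{for }g_i\in\C(T_E).
$$
If the restriction of $w$ to $\C(T_E)$ is trivial or toric, this shows that $w$ is toric. Otherwise we can scale $w$ so that it restricts to $\ord_{Q'}$ for a prime divisor $Q'$ on $T_E$. Then $P$ lies over a non-lc divisor $Q$, so $P$ is not lc, and
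$$
w|_\K=\frac{m_Q}e\ord_P=m_P\ord_P .
$$
It follows that $w(t)=l\,m_P=w(h)$, that is, $w(z)=0$. So $w$ is the valuation of the prime divisor $Q'\times\Gm$ on $T$, and its ramification index is $m_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-criterion}]
\emph{Step 1.} Take a toric presentation with all $m_P=1$. Dividing $T$ by the translations in $G$, we can assume that $G$ contains no non-trivial translation. Let $Z$ be the toric variety of Lemma \ref{l-toric}, so that $M=Z/G$.

The map $Z\to M$ is unramified along the prime divisors on $T$. Suppose that $g\in G$ fixes a boundary divisor pointwise, and let $e$ generate the corresponding ray. The linear part of $g$ fixes $e$ and acts trivially on the characters in $e^\perp$. So it is unipotent of finite order, hence trivial. Then $g$ is a translation, so $g=1$. This proves (1).

In particular, $Z$ is a model of the induced frame. Its lc divisors are the boundary divisors lying over $S$. Let $f_k$ be the primitive generators of their rays, and let $e_1,\dots,e_c$ be those of the remaining rays. Let $\gamma$ be the cone spanned by the $e_i$.

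The ring $\mathcal A$ of Proposition \ref{p-affine}, formed for $\C(T)$, is spanned by the characters $z^u$ with $u\in\gamma^\vee$. By that proposition, $\gamma$ is strictly convex, and no toric divisor whose ray lies in $\gamma$ is lc.\\

\emph{Step 2.} We claim that there is no relation
$$
v:=\sum_{i\in I}\alpha_ie_i=\sum_{j\in I'}\beta_je_j+\sum_{k\in I''}\delta_kf_k
$$
with positive rational coefficients, $I\ne\emptyset$, and $I\cap I'=\emptyset$. Suppose there is one. Every linear relation is a sum of relations with minimal support and compatible signs. So we can assume that every proper subset of the vectors involved is linearly independent. By Step 1, $v\ne0$, and the toric divisor $P_v$ given by $v$ is not lc.

The two sides of the relation define two simplicial cones containing $v$. All the prime divisors on the corresponding affine toric varieties are regular. Apply Lemma \ref{l-hartogs} on each of them. We find that $\dlog z^u$ is bounded at $P_v$ if $u$ vanishes on the $e_i$ with $i\in I$. The same holds if $u$ vanishes on the $e_j$ with $j\in I'$; the $f_k$ impose no condition because their divisors are lc.

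If $I''\ne\emptyset$, then the $e_i$ with $i\in I\cup I'$ are linearly independent, so the above characters $u$ span the whole character space. Then every $\dlog z^u$ is bounded at $P_v$. This means that $P_v$ is lc, a contradiction.

If $I''=\emptyset$, the above characters span $v^\perp$. As $P_v$ is not lc, $\dlog z^u$ is then bounded at $P_v$ if and only if $u\in v^\perp$. Exchanging $I$ and $I'$ if necessary, we can assume $|I|\ge2$. Let $U$ be the toric variety given by the star subdivision at $v$ of the cone spanned by the $e_i$ with $i\in I$. Monomial local equations of a multiple of $P_v\subset U$ satisfy the assumptions of Lemma \ref{l-moving}. But $P_v$ is the exceptional divisor of a weighted blowup, so it is covered by complete curves on which it is negative. This contradiction proves the claim.\\

\emph{Step 3.} By Step 2 the $e_i$ are linearly independent. Their sum lies in the relative interior of a cone $\gamma'$ of the fan of $Z$. So we can write
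$$
\sum e_i=\sum\beta_ie_i+\sum\delta_kf_k
$$
with non-negative rational coefficients which are positive exactly for the rays of $\gamma'$. Step 2 forces $\beta_i\ge1$ for all $i$. Then every $e_i$ spans a ray of $\gamma'$, and strict convexity of $\gamma'$ gives $\delta_k=0$ for all $k$. Thus $\gamma'=\gamma$, and the preimage of $M\setminus S$ in $Z$ is the affine toric variety $U_\gamma$.

The linear parts of $G$ permute the $e_i$. Choose a $G$-invariant sublattice complementary over $\Q$ to their span. Together with the $e_i$ it generates a sublattice of finite index, which defines a finite toric cover $\Gm^{n-c}\times\A^c\to U_\gamma$. Every element of $G$ lifts to this cover. This proves (2).\\

\emph{Step 4.} Assume that $\V$ has weights $\le-3$ and that $c<n$. Pick a character $u\ne0$ vanishing on all the $e_i$. Then $\dlog z^u$ is bounded at every prime divisor of $Z$. By Lemma \ref{l-hartogs}, it is a non-zero global section of $\cE^\vee$ on a unipotent cover. However, by Lemma \ref{l-ample} there is a curve through a general point on which $\cE$ is ample. This contradiction proves (3).
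\end{proof}

\section{\bf Lagrangian fibrations}

In this section, we show that the base in Theorem \ref{t-main} is a model of a Hodge frame. We keep the notation of the theorem and put $U=Y_{\rm reg}\setminus D$. Maximality enters through the next lemma. In the terminology of \cite{Har20}, it says that the pair has pure weight $2$.

\begin{lem}\label{l-pure}
We have $F^2H^2(U,\C)=I^{2,2}$, and this space contains $\sigma$.
\end{lem}
\begin{proof}
Let $W\to Y$ be a log resolution which is an isomorphism over $U$, with $\Theta=W\setminus U$ a simple normal crossing divisor. Then $F^2H^2(U,\C)=H^0(\Omega^2_W(\log\Theta))$. This contains $\sigma$ by \cite[Theorem 1.5]{GKKP11}. It remains to show that this space injects into $\Gr_4^W$.

Suppose that $\rho\ne0$ is in the kernel. Then all its double residues vanish. So $\rho$ vanishes, as a section of $\Omega^2_W(\log\Theta)$, at a point lying on $2n$ divisors of log discrepancy zero. Blowing up this point, we can assume that $\rho$ vanishes along a divisor $Q$ of log discrepancy zero.

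Run an MMP on $K_W+\Theta$ over $Y$ to obtain a dlt model of $(Y,D)$. It contracts exactly the exceptional divisors of positive log discrepancy. A general complete intersection curve on this model gives a movable curve $C$ on $W$ with
$$
(K_W+\Theta)\cdot C=0,\qquad Q\cdot C>0 .
$$
The quotient of $\Omega^2_W(\log\Theta)$ by the saturation of $\cO_W\rho$ then has negative degree on $C$. But $K_W+\Theta$ is pseudo-effective. So by \cite[Theorem 1.3]{CP19}, every torsion-free quotient of a tensor power of $\Omega^1_W(\log\Theta)$ has non-negative degree on movable curves. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
\emph{Step 1.} In this step we adjust $\sigma$. A general fibre $Y_b$ is an abelian variety, since it is Lagrangian with trivial normal bundle. Let $L$ be the kernel of $H^2(U,\Q)\to H^2(Y_b,\Q)$. The target is pure of weight $2$. So by Lemma \ref{l-pure}, every form in $F^2H^2(U,\C)$ lies in $L_\C$ and vanishes on $Y_b$.

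The $n$-th power of such a form is a constant multiple of $\sigma^n$, so non-degeneracy is an open condition. Thus we can replace $\sigma$ with a nearby form whose image spans a rational line in $\Gr^W_4L$. Let $H_0\subset L(2)$ be the preimage of this line. Then $F^0H_0=\C\sigma$, and after rescaling $\sigma$ there is a surjection $H_0\to\Q(0)$ sending $\sigma$ to $1$.\\

\emph{Step 2.} In this step we construct the Hodge frame. Let $B^\circ\subset B$ be a smooth dense open subset over which $f$ is smooth with fibres inside $U$. Put $\V=R^1f_*\Q(2)$ on $B^\circ$. It is pure of weight $-3$, with $F^0\V=0$ and $F^{-1}\V=f_*\Omega^1_{Y/B}$. The Leray spectral sequence gives a morphism of mixed Hodge structures $\delta\colon H_0\to H^1(B^\circ,\V)$.

For any admissible variation $\mathbb W$ on $B^\circ$, the natural map
$$
{\rm Ext}^1_{\rm adm}(\Q(0),\mathbb W)\to{\rm Hom}_{\rm MHS}(\Q(0),H^1(B^\circ,\mathbb W))
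$$
is surjective. This follows from \cite{Sa90} and the vanishing of ${\rm Ext}^2$ for mixed Hodge structures. Applying it to $\mathbb W=\V\otimes H_0^\vee$, we get an admissible extension
$$
0\to\V\to\HH\to H_0\to0
$$
with connecting map $\delta$. Let $\omega\in F^0\HH$ be the lift of $\sigma$.

Both $\nabla\omega$ and the contraction map $v\mapsto(\iota_v\sigma)|_{Y_b}$ are $1$-forms with values in $F^{-1}\V$, and up to sign they represent $\delta(\sigma)$. Pull them back to any curve mapping to $B^\circ$ over whose completion the family is semi-stable. Both are logarithmic there, the second because $\sigma$ is a logarithmic form. So they agree up to sign by (H3). The contraction map is an isomorphism because $f$ is Lagrangian. Therefore $\V\subset\HH$ is a Hodge frame on $\C(B)$.\\

\emph{Step 3.} In this step we show that $B$ is a model. Let $g$ be a regular function on an open subset $B_1\subset B$. Define the Hamiltonian field $\xi_g$ by $\iota_{\xi_g}\sigma=f^*dg$. It is regular on the log smooth locus of $(Y,D)$ over $B_1$, hence on all of $f^{-1}B_1$ by normality. Under the isomorphism of Step 2, $dg$ corresponds up to sign to the translation-invariant field
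$$
\xi_g|_{Y_b}\in H^0(Y_b,\Omega^1_{Y_b})^\vee .
$$

Embed $Y$ in a projective space and let $\kappa$ be the Fubini--Study form. As $f$ is proper, the $\kappa$-length of $\xi_g$ is bounded over compact subsets of $B_1$. The flat K\"ahler form on $Y_b$ in the class of $\kappa$ is the average of $\kappa|_{Y_b}$ over all translations. So the flat length of $\xi_g|_{Y_b}$ satisfies the same bound. Up to a constant, this length is the Hodge norm of $dg$.

On the other hand, the Hodge norms of local sections of $\cE$ grow at most like a power of $|\log|t||$ near a boundary divisor $t=0$ \cite{Sch73}. So the values of $dg$ on these sections have no poles. Thus every prime divisor of $B$ is regular. Theorem \ref{t-criterion} now gives (1), and it shows that $B\setminus S\simeq\A^n/G$ for a finite monomial group $G$.\\

\emph{Step 4.} In this step we show that $S=f(D)$. Let $P$ be a divisor of $\C(B)$, given by $t=0$ near a general point on a resolution. Consider the fibre integral of the measure $|\sigma^n|^2$. Up to a constant, its density is the square of the Hodge norm of $\partial_t\wedge\partial_{x_2}\wedge\dots\wedge\partial_{x_n}$ in $\det\cE$. This is $|t|^{2a(P)-2}$ up to factors bounded by powers of $|\log|t||$. Therefore
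$$
a(P)=\sup\{\lambda\in\mathbb R: |t|^{-2\lambda}|\sigma^n|^2\text{ is integrable over a neighbourhood of that point}\}.
$$
The right-hand side is the lc threshold of the pullback of $P$ with respect to the crepant pullback of $(Y,D)$, over the generic point of $P$. So $P$ is lc if and only if some divisor over $Y$ of log discrepancy zero lies over $P$.

All the lc centres of $(Y,D)$ lie in $D$, hence $S\subseteq f(D)$. Conversely, a component $D_i$ of $D$ does not dominate $B$. So it lies over an lc divisor of $\C(B)$, whose centre is $f(D_i)$. The variety $B\setminus S$ has coordinate ring $\mathcal A$ by Lemma \ref{l-same-divisors}. So this centre lies in $S$ by Proposition \ref{p-affine}(2). This proves (2).\\

\emph{Step 5.} Assume that $B$ is smooth. It is rationally connected, hence simply connected. By purity of the branch locus, the toric cover in (1) is \'etale, so it is an isomorphism. Then $B\setminus f(D)$ is the smooth affine toric variety $U_\gamma$ with $\dim\gamma=n$, that is, $\A^n$. This proves (3).
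\end{proof}

\section{\bf Examples and questions}\label{s-examples}

In this section, we show that Theorem \ref{t-main} is sharp, and we mention two problems that it leaves open.

\begin{exa}\label{exa-perm}
Let $(Y_1,D_1)\to\PP^1$ be as in Example \ref{exa-surface}, with $D_1$ lying over $\infty$. Let $G$ be any group of permutations of $n$ letters. It acts on $Y_1^n$ freely in codimension one and preserves the product symplectic form. So $Y=Y_1^n/G$, with the image $D$ of the product boundary, is a maximal log symplectic pair. It has a Lagrangian fibration with
$$
B=(\PP^1)^n/G,\qquad B\setminus f(D)=\A^n/G .
$$
For suitable $G$ this quotient is not even stably rational \cite{Sal84}. So $B$ need not be toric, and unirationality cannot be improved to rationality.
\end{exa}

\begin{exa}
Maximality cannot be dropped. Let $C$ be an elliptic curve, $Y=C\times\PP^1$, and $D=C\times\{0,\infty\}$. The second projection is a Lagrangian fibration with $B\setminus f(D)=\Gm$. Taking the product with $C\times C\to C$ gives an example whose base is not unirational.
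\end{exa}

\begin{quest}
What are the bases of Lagrangian fibrations of log symplectic pairs whose boundary is neither empty nor maximal?
\end{quest}

Hacking, Keel and Yu conjecture that the compactified moduli spaces of smooth polarised log Calabi--Yau pairs with maximal boundary have finite toric covers \cite[Conjecture 1.2]{HKY20}. We do not prove this conjecture. One expects the periods of the volume form to define a Hodge frame on such a moduli space, but we know of no substitute for Step 3 of the proof of Theorem \ref{t-main} in that setting.

\begin{quest}
Is the normalisation of such a compactified moduli space a model of a Hodge frame?
\end{quest}

\end{document}
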